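\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
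\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Wr}{\mathrm{Wr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\disc}{disc}
\renewcommand{\bar}{\overline}

\begin{document}

\title[Uniform generic ordinarity]{Uniform generic ordinarity of one-parameter families with large monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katz conjectured, and Zhu proved, that the family $y^2=x^d-dx+t$ is generically ordinary at all primes beyond a bound depending on $d$. We show that one bound serves for all families of a given genus. There is a constant $P(g)$ such that every family of genus-$g$ curves over the $t$-line, defined over a number field and with Zariski dense monodromy, is generically ordinary at every prime of good reduction above $p>P(g)$. Its mod $p$ monodromy group is then $\GL_g(\F_p)$ up to sign. The same holds for principally polarized abelian varieties, and over base curves of bounded genus. We also show that, for $p$ larger than an absolute constant, every principally polarized abelian surface over $\bar\F_p(t)$ with Zariski dense monodromy is ordinary.
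\end{abstract}

\maketitle

\section{Introduction and statement of results}

An abelian variety of dimension $g$ in characteristic $p$ is \emph{ordinary} if it has $p^g$ geometric points killed by $p$. Equivalently, its \emph{Hasse invariant}, the determinant of the Hasse--Witt matrix, is nonzero. A family is \emph{generically ordinary} if its generic fiber is ordinary. For curves these words refer to the Jacobian. The universal principally polarized abelian variety is generically ordinary for every $p$, and the monodromy group of its $p$-torsion points is $\GL_g(\F_p)$ \cite{FC}. A one-parameter family, however, may fall into the non-ordinary locus when it is reduced modulo $p$.

In 2018 Katz conjectured that for the family $y^2=x^d-dx+t$, which has large monodromy, this happens only for $p$ below a quadratic bound in $d$. Zhu \cite{Zhu1} proved the conjecture by computing the leading coefficient of the Hasse invariant. In \cite{Zhu2} she treated $y^2=x^d+a_{d-1}x^{d-1}+\dots+a_1x+t$ for odd $d$ and general coefficients, with a bound that depends on the coefficients. Earlier work includes the explicit families of Miller \cite{Mil} and, for $g=2$, the $\ell$-adic method of Sawin \cite{Saw}. The introduction of \cite{Zhu1} asks what happens for an arbitrary family with large monodromy. We study the uniform version of that question.

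\begin{question}\label{Q:main}
Is there a bound depending only on $g$, beyond which every family of genus-$g$ curves over the $t$-line with large monodromy is generically ordinary at all of its primes of good reduction?
\end{question}

These families have arbitrarily large degree and arbitrarily many singular fibers. They are not parametrized by a scheme of finite type, so such a bound cannot be obtained by spreading out.

\begin{notation}\label{N:main}
Let $K$ be the function field of a smooth projective curve over an algebraically closed field $k$ of characteristic $\ne2$. Let $A/K$ be a principally polarized abelian variety of dimension $g\ge1$, with rational $2$-adic Tate module $V_2A$.

We say that $A$ has \emph{dense monodromy} if the image of $\Gal(K^{\rm sep}/K)$ is Zariski dense in $\Sp(V_2A)$. Let $s(A)$ be the number of places at which inertia does not act on $V_2A$ through $\{\pm1\}$. Let $h(A)$ be the stable height, that is, the degree of the Hodge bundle of a semi-abelian model over a finite extension $K'$, divided by $[K':K]$. If $A$ is ordinary in characteristic $p$, let
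\[
\rho_A:\Gal(K^{\rm sep}/K)\longrightarrow\GL_g(\F_p)
\]
be the action on $A[p](\bar K)$. We call $\rho_A$ \emph{surjective up to sign} if its image and $-1$ generate $\GL_g(\F_p)$.
\end{notation}

By a \emph{family} over a number field $F$ we mean a principally polarized abelian scheme $\cA\to U$, where $U/F$ is a smooth geometrically connected curve. It has \emph{good reduction} at $\fp$ if $U$ extends to the complement of a finite \'etale divisor in a smooth proper curve over $\cO_{F,\fp}$, and $\cA$ extends to an abelian scheme over this complement.

\begin{theorem}\label{T:main}
For all $g\ge1$ and $\gamma\ge0$ there is a constant $P(g,\gamma)$ with the following property. Let $\cA\to U$ be a family of relative dimension $g$ over any number field, where $U$ has genus at most $\gamma$. Suppose that its topological monodromy group is Zariski dense in $\Sp_{2g}$. Then at every prime $\fp$ of good reduction above $p>P(g,\gamma)$, the reduction is generically ordinary, and its geometric mod $p$ monodromy representation is surjective up to sign.
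\end{theorem}

\begin{remark}
The case $\gamma=0$ answers Question \ref{Q:main}. Good reduction is needed. For odd $d$ and $p\equiv-1\pmod d$, the family $y^2=x^d+px+t$ has large monodromy and is supersingular modulo $p$.
\end{remark}

Theorem \ref{T:main} follows from a statement in characteristic $p$ which assumes no lifting.

\begin{theorem}\label{T:ratio}
For all $g\ge1$ and $B>0$ there is a constant $P$ with the following property. Suppose that $k$ has characteristic $p>P$, that $A/K$ has dense monodromy, and that
\[
\max\{h(A),\genus(K)\}\le B\,(s(A)+1).
\]
Then $A$ is ordinary and $\rho_A$ is surjective up to sign.
\end{theorem}

The sign cannot be removed. A quadratic twist preserves the hypotheses, and it can make $\det\rho_A$ take square values when $g$ is odd and $p\equiv3\pmod 4$. The next consequence allows any degree in $t$.

\begin{corollary}\label{C:hyper}
For every $d\ge5$ there is a constant $P$ with the following property. Let $k$ have characteristic $p>P$. Let $\Phi\in k[t][x]$ be irreducible and monic of degree $d$ in $x$, with $\disc_x\Phi$ squarefree. Then the curve $y^2=\Phi(x,t)$ over $k(t)$ is ordinary, and its mod $p$ monodromy representation is surjective up to sign.
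\end{corollary}

For ordinarity one can also work with the gonality of the base.

\begin{theorem}\label{T:gon}
For all $g,\gamma\ge1$ there is a constant $P$ with the following property. Suppose that $k$ has characteristic $p>P$, that $K$ has gonality at most $\gamma$, and that $A/K$ has dense monodromy. Assume one of the following:
\begin{enumerate}
\item no nonzero subspace of $H^0(A,\Omega^1_{A/K})$ is stable under the Gauss--Manin connection;
\item $g=2$.
\end{enumerate}
Then $A$ is ordinary.
\end{theorem}

\begin{remark}
Condition (1) is a separability condition. For $g=1$ it says that $j(A)\notin K^p$. We do not know whether it can be dropped for $g\ge3$. Our constants are not explicit, so we do not recover the quadratic bound of \cite{Zhu1} for Katz's family.
\end{remark}

Our proof begins with Igusa's observation \cite{Igu} that the Hasse invariant satisfies a Picard--Fuchs equation. If the invariant vanishes identically, then a Wronskian argument, as in St\"ohr--Voloch \cite{SV}, gives a proper horizontal subbundle of the primitive part of $\bigwedge^gH^1_{\rm dR}$, with control on its degree. For one fixed family and large $p$, this already contradicts irreducibility in characteristic zero.

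The new point is Theorem \ref{T:irr}, which excludes such subbundles uniformly. At each singular fiber a horizontal subbundle is preserved to high order by the local monodromy operator. An auxiliary section shows that this cannot happen at too many points. This use of expansions at the boundary is in the spirit of Runge's method and of the work of Andr\'e \cite{And} and Nadel \cite{Nad}. The comparison of the height with the number of bad places also underlies the uniform bounds for torsion of Hindry--Silverman \cite{HS} and Looper--Yap \cite{LY}.

Section \ref{S:contact} constructs the auxiliary section, and Section \ref{S:irr} proves Theorem \ref{T:irr}. In Section \ref{S:Hasse} we apply it to the Hasse invariant and to logarithmic differentials. The results above are deduced in Section \ref{S:final}.

\section{Contact of curves with a formal section}\label{S:contact}

\subsection{Sequences of curves}

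We shall argue with sequences of counterexamples. Let $k_i$ be algebraically closed fields of characteristic $p_i\to\infty$. Fix homomorphisms $\bar\Z\to k_i$ and an embedding $\bar\Q\subset\C$. Any finite collection of varieties, morphisms, coherent sheaves and sections over $\bar\Q$ has a model over some $\cO_F[1/N]$. It can therefore be reduced to $k_i$ for all large $i$, and we denote the reductions by the same letters. Constants in $O(\cdot)$ are independent of $i$.

Let $Y/\bar\Q$ be an irreducible projective variety, and let $f_i:C_i\to Y$ be nonconstant maps from smooth projective connected curves over $k_i$. We call the sequence \emph{generic} if each proper closed subvariety of $Y$, defined over $\bar\Q$, contains $f_i(C_i)$ for only finitely many $i$. In that case
\begin{equation}\label{E:big}
\deg f_i^*L'=O(\deg f_i^*L)
\end{equation}
for every big line bundle $L$ and every line bundle $L'$, because $L^a\otimes L'^{\pm1}$ have nonzero sections for some $a$. A generic sequence lifts, for large $i$, to a generic sequence on any projective birational modification of $Y$.

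\subsection{An auxiliary section}

\begin{proposition}\label{P:contact}
Let $Y$ be smooth, let $L$ be ample, and let $f_i$ be generic, with $d_i=\deg f_i^*L$. Let $Z\subsetneq Y$ be a smooth irreducible closed subvariety and $\cW$ a vector bundle on $Y$. Let $\phi$ be a nonzero section of $\cW$ on the formal completion of $Y$ along $Z$. For every $\varepsilon>0$ there is an integer $N$ such that, for all large $i$,
\[
\#\{x\in f_i^{-1}(Z):\ord_xf_i^*\phi\ge N\}\le\varepsilon d_i .
\]
\end{proposition}

The condition $\ord_xf_i^*\phi\ge N$ involves only $\phi$ modulo the $N$th power of the ideal of $Z$. It is therefore meaningful for large $i$.

\begin{proof}
By \eqref{E:big} we may blow up $Z$ and change $L$. So assume that $Z$ is a divisor, with equation $q\in H^0(\cO(Z))$. Write $\phi=q^c\phi'$ with $\phi'|_Z\ne0$. Choose a map $\cW(-cZ)\to L^b$ under which the image $\phi_0$ of $\phi'$ is nonzero on $Z$.

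Let $m=\dim Y$, and let $W_r\subset Y$ be the subscheme defined by $q^r=\phi_0=0$. Then $W_1$ is empty or has dimension $m-2$. The pair $(\phi_0,q)$ is a regular sequence along $W_1$, so there are exact sequences
\[
0\to\cO_{W_1}(-jZ)\to\cO_{W_{j+1}}\to\cO_{W_j}\to0 .
\]
Hence, for $0\le u\le r$,
\[
h^0(W_r,L^u)\le\sum_{j<r}h^0(W_1,L^u(-jZ))\le c_1r^{m-1},
\]
with $c_1$ independent of $r$ and $u$. On the other hand, $h^0(Y,L^u)$ grows like a positive multiple of $u^m$. So for large $r$ there is a nonzero $\sigma\in H^0(Y,L^u)$ that vanishes on $W_r$, with $u\le c_2r^{1-1/m}$.

Put $N=(c+1)r$, and let $x$ be one of the points to be counted. At most $c_3d_i/r$ points have $\ord_xf_i^*q>r$, by \eqref{E:big}. At each of the others we have $\ord_xf_i^*\phi_0\ge N-cr=r$, and so $\ord_xf_i^*\sigma\ge r$. For large $i$ the section $f_i^*\sigma$ is nonzero and has $ud_i$ zeros. The total number of points is therefore at most $(c_3r^{-1}+c_2r^{-1/m})d_i$. Now take $r$ large.
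\end{proof}

High contact will come from the following observation.

\begin{lemma}\label{L:flat}
Consider a free $k[[t]]$-module with a logarithmic connection whose residue is nilpotent. Suppose that $k$ has characteristic $0$ or at least $N$. If $v(0)=0$ and $\nabla_{t\,d/dt}v\equiv0\pmod{t^N}$, then $v\equiv0\pmod{t^N}$.
\end{lemma}

\begin{proof}
If the leading term of $v$ were $v_jt^j$ with $0<j<N$, then $(j+\mathrm{Res})v_j=0$. But $j+\mathrm{Res}$ is invertible.
\end{proof}

\section{Horizontal subbundles of small degree}\label{S:irr}

\subsection{Marked curves}

Let $M$ be the moduli scheme of principally polarized abelian varieties of dimension $g$ with symplectic level $4$ structure. Fix a smooth projective toroidal compactification $\bar M$ to which the action of $\Sp_{2g}(\Z/4)$ extends \cite{FC}. We use three standard facts.

\begin{itemize}
\item[(F1)] The bundle $H=H^1_{\rm dR}$ extends to a symplectic bundle on $\bar M$. The Gauss--Manin connection $\nabla$ has logarithmic poles and nilpotent residues, and the Hodge bundle $E\subset H$ is a Lagrangian subbundle \cite[Ch.~VI]{FC}.
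\item[(F2)] A power of $\lambda=\det E$ is the pullback of an ample bundle on the minimal compactification of $M$ \cite[Ch.~V]{FC}.
\item[(F3)] In characteristic $p$, Frobenius and Verschiebung give an exact sequence of bundles with connection on all of $\bar M$,
\[
0\to (E^\vee)^{(p)}\to H\to E^{(p)}\to0 ,
\]
see \cite{EG} and \cite[Theorem 6.2.1]{GK}. The image $H^c$ of the first map is Lagrangian.
\end{itemize}

Fix $n\ge1$. Put $X=\bar M^n$, $\partial=X\setminus M^n$ and $\Gamma=\Sp_{2g}(\Z/4)\wr S_n$. We write $\cA_j$, $H_j$, $\lambda_j$ for the universal objects pulled back from the $j$th factor. The group $\Gamma$ acts on $X$, on $\prod\cA_j$ and on $\bigoplus H_j$. The reader may take $n=1$ at first. Larger $n$ will serve to pass from a base curve to $\mathbb P^1$.

\begin{definition}
A \emph{marked curve} consists of a smooth projective connected curve $C$, a subgroup $G\subset\Gamma$ acting on $C$, and a $G$-equivariant map $f:C\to X$. We require that $G$ be transitive on $\{1,\dots,n\}$, that $f(C)\not\subset\partial$, and that $f^*\cA_1$ have dense monodromy. The action on $C$ need not be faithful. We write $G_1\subset G$ for the stabilizer of the index $1$.

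A point $x\in C$ is \emph{critical} if $f(x)\in\partial$, or if $x$ is fixed by some $\tau\in G$ with $\tau\circ f\ne f$.
\end{definition}

Let $s$ be the number of critical points, and let $h=\deg f^*\lambda_1$. Let $\Omega$ be the sheaf of differentials on $C$ with logarithmic poles along $f^{-1}(\partial)$. For any sequence of marked curves over the fields $k_i$, and any ample $L$ on $X$, we have
\begin{equation}\label{E:degree}
\deg f_i^*L=O(h_i),\qquad s_i=O(h_i).
\end{equation}
Indeed, by (F2) some $(\bigotimes\lambda_j)^a\otimes L^{-1}$ is generated over $M^n$ by its global sections, and all the $f_i^*\lambda_j$ have degree $h_i$. This gives the first estimate. For the second, a critical point maps to $\partial$ or to a fixed locus $X^\tau$ that does not contain $f_i(C_i)$. These finitely many sets are cut out by sections of a fixed power of $L$.

\begin{definition}
A sequence of marked curves is \emph{balanced} if $s_i\ge1$, $h_i=O(s_i)$ and $\genus(C_i)=O(s_i)$.
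\end{definition}

Until the end of Section \ref{S:Hasse} we fix a balanced sequence. We often omit the index $i$.

\subsection{Bounded bundles}

A sequence of vector bundles on the curves $C_i$ is \emph{bounded} if the ranks are bounded and each member has a filtration whose quotients are line bundles of degree $O(s_i)$. Duals and tensor products of bounded bundles are bounded, and so is $\Omega$. Subbundles are always understood to be saturated.

Let $\cU$ be a subbundle of a bundle $\cW$ with a connection $\cW\to\cW\otimes\Omega$. The \emph{second fundamental form} of $\cU$ is the induced linear map $\cU\to(\cW/\cU)\otimes\Omega$. Let $\cU^-$ be its kernel, and define $\cU^+\supset\cU$ so that $(\cU^+/\cU)\otimes\Omega$ is its saturated image.

\begin{lemma}\label{L:bounded}
\leavevmode
\begin{enumerate}
\item A subbundle of a bounded bundle is bounded if its degree is at least $-O(s)$. The quotient is then bounded.
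\item A map between bounded bundles has bounded kernel and bounded saturated image. The torsion of its cokernel has length $O(s)$.
\item The pullback of a fixed vector bundle on $X$ is bounded.
\item If $\cU\subset\cW$ are bounded, then so are $\cU^-$, $\cU^+$, and the smallest horizontal subbundle containing $\cU$.
\end{enumerate}
\end{lemma}

\begin{proof}
Intersecting a subsheaf with the given filtration produces line bundles of degree at most $O(s)$. So subsheaves of bounded bundles have degree at most $O(s)$, and quotients have degree at least $-O(s)$. If the sum of these line bundle degrees is at least $-O(s)$, then each is $O(s)$. This proves (1) for the subbundle, and duality gives it for the quotient.

In (2), the image is a quotient of the source and its saturation is a subbundle of the target. Both therefore have degree $O(s)$, and (1) applies. For (3), embed the bundle in a sum of copies of some $L^a$, and use \eqref{E:degree} and (1). Part (4) follows from (2), since the horizontal subbundle is reached by applying $\cU\mapsto\cU^+$ a bounded number of times.
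\end{proof}

\subsection{Uniform irreducibility}

Let $V$ be an irreducible representation of $\Sp_{2g}$ over $\bar\Q$. Let $V(H_j)$ be the bundle with connection that it associates to $H_j$.

\begin{theorem}\label{T:irr}
Let $\cD_i\subset f_i^*V(H_1)$ be a bounded sequence of horizontal, $G_1$-stable subbundles. Then for all large $i$, either $\cD_i=0$ or $\cD_i=f_i^*V(H_1)$.
\end{theorem}

\begin{proof}
Suppose not. Passing to a subsequence, we may assume that $G$ and the rank of $\cD_i$ are constant, and that each $\cD_i$ is nonzero and proper.

\smallskip\noindent
\textbf{Step 1: a variety in characteristic zero.}
The translates of $\cD_i$ under $G$ give a horizontal subbundle of each $f_i^*V(H_j)$. They define an equivariant lift of $f_i$ to the fiber product over $X$ of the Grassmann bundles of the $V(H_j)$. Since $\cD_i$ is bounded, the lift has degree $O(s_i)$ for any fixed ample bundle.

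Let $Y_0$ be a minimal closed subvariety of this fiber product, over $\bar\Q$, that contains infinitely many of the lifted curves. Keep only those curves. By minimality, $Y_0$ is irreducible and $G$-stable, and the sequence is generic in $Y_0$.

Choose a $G$-equivariant projective resolution $Y\to Y_0$ on which the preimage $\partial_Y$ of $\partial$ is a simple normal crossings divisor. After blowing up its strata in order of increasing dimension, we may assume that distinct components of $\partial_Y$ in the same $G$-orbit are disjoint. We obtain a generic sequence of equivariant maps, again written $f_i:C_i\to Y$. By \eqref{E:big} their degrees $d_i$ are $O(s_i)$.

On $Y$ put $\cW=\bigoplus_jV(H_j)$. Let $\cD\subset\cW$ be the sum of the tautological subbundles. Its pullback to each $C_i$ is horizontal, although $\cD$ itself need not be.

Let $Y^\circ=Y\setminus\partial_Y$. Let $\Pi\subset\Sp_{2g}^n$ be the identity component of the Zariski closure of the monodromy group of $\bigoplus H_j$ on $Y^\circ(\C)$. For large $i$ the pair $(Y,\partial_Y)$ has good reduction. The $2$-adic monodromy is a pro-$2$ group, because of the level structure. By specialization of the tame fundamental group \cite[XIII]{SGA1}, it is the same over $\C$ and over $k_i$. It contains the monodromy on $C_i$. Hence
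\begin{equation}\label{E:onto}
\Pi\text{ maps onto each of the $n$ factors }\Sp_{2g}.
\end{equation}

\smallskip\noindent
\textbf{Step 2: sorting the critical points.}
We have $\deg f_i^*\partial_Y=O(s_i)$. So at half or more of the critical points, the multiplicity of $f_i^*\partial_Y$ is below a fixed constant. These points fall into finitely many types. Passing to a subsequence, we find $c>0$ and sets $\Sigma_i\subset C_i$ with $\#\Sigma_i\ge cd_i$, of one of the following two kinds.

\begin{itemize}
\item[(a)] There are components $D_1,\dots,D_r$ of $\partial_Y$, positive integers $e_1,\dots,e_r$, and a component $Z$ of $\bigcap D_a$, such that $f_i(\Sigma_i)\subset Z$. At each point of $\Sigma_i$ the curve meets $D_a$ with multiplicity $e_a$ and meets no other component of $\partial_Y$.
\item[(b)] There are an element $\tau\in G$ that acts nontrivially on the image of $Y$ in $X$, and a component $Z\not\subset\partial_Y$ of $Y^\tau$, such that $f_i(\Sigma_i)\subset Z$.
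\end{itemize}
In both cases $Z$ is smooth and $Z\ne Y$.

\smallskip\noindent
\textbf{Step 3: the local monodromy operator.}
We construct a horizontal automorphism $T$ of $\bigoplus H_j$ on an analytic neighborhood of $Z(\C)$. It suffices to define it off $\partial_Y$. Since the residues are nilpotent, single-valued horizontal maps extend across $\partial_Y$.

In case (a), the monodromy $T_a$ around $D_a$ is central in the local monodromy group at each point of $D_a$. It is thus a horizontal automorphism near $D_a$. Put $T=\prod T_a^{e_a}$, and let $\Theta$ be the endomorphism $-(2\pi\sqrt{-1})^{-1}\log T$ of $\cW$. Its restriction to $Z$ is $\sum e_a\mathrm{Res}_{D_a}\nabla$.

In case (b), $\tau$ preserves each branch of $\partial_Y$ through a point of $Z$. Near such a point choose coordinates in which $\tau$ is diagonal and the branches are coordinate hyperplanes. Then $Z$ is a coordinate subspace contained in no branch. So the complement of $\partial_Y$ in a small polydisc deformation retracts onto its intersection with $Z$. The action of $\tau$ on $\bigoplus H_j|_Z$ is horizontal, and hence extends uniquely to a horizontal automorphism $T$ near $Z$. Let $\Theta$ be the induced automorphism of $\cW$.

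In both cases the completion of $\Theta$ along $Z$ is algebraic, by GAGA on the infinitesimal neighborhoods of $Z$. By Lemma \ref{L:flat}, applied on formal arcs, it is the only horizontal formal endomorphism with its restriction to $Z$. That restriction is defined over $\bar\Q$, and therefore so is the completion.

We claim that $T$ normalizes $\Pi$ and does not centralize it. In case (a), $T$ is a unipotent element of $\Pi$. It is the monodromy around a disc that meets each $D_a$ with multiplicity $e_a$ at a general point of $Z$. Some $\cA_j$ has bad reduction at the center of this disc, so $T\ne1$. By \eqref{E:onto}, $T$ is not central.

In case (b), take a base point $y\in Z\cap Y^\circ$. Then $\tau$ acts on $\pi_1(Y^\circ(\C),y)$, so $T$ normalizes $\Pi$. Suppose that $T$ centralizes $\Pi$. Then it extends to a horizontal endomorphism on a finite \'etale cover of $Y^\circ$. It is a morphism of Hodge structures at $y$, hence everywhere, by the theorem of the fixed part \cite[4.1]{DelH}. For $y'$ near $y$, the map $\tau T^{-1}$ from the fiber at $y'$ to the fiber at $\tau y'$ is parallel transport. It preserves the summands, the polarizations and the level structures, and we have just seen that it preserves the Hodge structures. So $y'$ and $\tau y'$ have the same image in $M^n$. This contradicts the choice of $\tau$, and the claim is proved.

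\smallskip\noindent
\textbf{Step 4: $T$ preserves $\cD$.}
Let $\phi:\cD\to\cW/\cD$ be the map induced by $\Theta$, and let $x\in\Sigma_i$. Then $f_i^*\phi$ vanishes at $x$. In case (a), this is because $\Theta(f_i(x))$ is the residue of $f_i^*\nabla$ at $x$, which preserves the fiber of the horizontal subbundle $f_i^*\cD$. In case (b), it is because $\cD$ is $G$-stable.

Fix $N$. For large $i$ we can reduce $\Theta$ modulo the $(N+1)$st power of the ideal of $Z$ to $k_i$, and the reduction is horizontal modulo the $N$th power. Since $f_i^*\cD$ is horizontal, $f_i^*\phi$ is horizontal to order $N$ at $x$. Lemma \ref{L:flat} gives $\ord_xf_i^*\phi\ge N$ for every $x\in\Sigma_i$. Now $N$ is arbitrary and $\#\Sigma_i\ge cd_i$. By Proposition \ref{P:contact}, $\phi=0$. Thus $T$ preserves $\cD$ on an analytic neighborhood of $Z$.

\smallskip\noindent
\textbf{Step 5: analytic continuation.}
Trivialize $\cW$ by parallel transport on the universal cover of $Y^\circ(\C)$. Then $\cD$ becomes a holomorphic map to a Grassmannian, equivariant for the monodromy. The elements of $\Sp_{2g}\wr S_n$ that fix every value of this map form an algebraic subgroup normalized by $\Pi$. By Step 4 and the identity theorem, it contains $T$. It therefore contains the group generated by the commutators $[\pi,T]$ with $\pi\in\Pi$.

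By Step 3, this group is a nontrivial connected normal subgroup of $\Pi$. By \eqref{E:onto} it maps onto at least one factor $\Sp_{2g}$. That factor then preserves a nonzero proper subspace of $V$, a contradiction.
\end{proof}

\section{The Hasse invariant on balanced curves}\label{S:Hasse}

In this section $H$, $E$, $H^c$ and $\lambda$ denote the pullbacks to $C$ from the first factor of $X$. All statements hold for large $i$.

\subsection{Nonvanishing}

Let $V_m$ be the space of forms of degree $m$ on the Lagrangian Grassmannian in its Pl\"ucker embedding. It is an irreducible representation of $\Sp_{2g}$, by the Borel--Weil theorem. Put $\cV_m=V_m(H)$. The wedge pairing $\langle\ ,\ \rangle$ identifies $\cV_1$ with its dual, the primitive part of $\bigwedge^gH$.

Both $\lambda$ and $\nu=\det H^c\cong\lambda^{-p}$ are line subbundles of $\cV_1$. By (F3), $\nu$ is locally generated by a horizontal section. The pairing $\lambda\otimes\nu\to\cO_C$ is the determinant of the Hasse--Witt map $(E^\vee)^{(p)}\to H/E=E^\vee$. It is thus the Hasse invariant $\Ha\in H^0(C,\lambda^{p-1})$.

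\begin{lemma}\label{L:eval}
Fix $m\ge1$, and let $\cU\subset\cV_m$ be a nonzero, bounded, $G_1$-stable subbundle. Then the evaluation map $\cU\to\nu^{-m}$ is nonzero.
\end{lemma}

\begin{proof}
The evaluation map $\cV_m\to\nu^{-m}$ is horizontal and surjective. If its kernel contained $\cU$, it would contain the horizontal subbundle generated by $\cU$. By Lemma \ref{L:bounded} and Theorem \ref{T:irr}, that subbundle is all of $\cV_m$.
\end{proof}

Taking $m=1$ and $\cU=\lambda$ gives the following.

\begin{proposition}\label{P:ord}
The family $f^*\cA_1$ is generically ordinary.
\end{proposition}

\subsection{Simple zeros}

The next proof uses Stepanov's method \cite{Ste}.

\begin{proposition}\label{P:simple}
The Hasse invariant has $(1+o(1))ph$ simple zeros on $C$.
\end{proposition}

\begin{proof}
There are $(p-1)h$ zeros in all, and $s=o(ph)$ by \eqref{E:degree}. We show that the multiple zeros contribute $o(ph)$.

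Let $R$ be the rank of $\cV_1$. Near a point $x$, let $v$ generate $\lambda$, let $w$ be a horizontal generator of $\nu$, and let $\delta$ generate $\Omega^\vee$. By Theorem \ref{T:irr}, the derivatives of $v$ span $\cV_1$ at the generic point. So the Wronskian $v\wedge\nabla_\delta v\wedge\dots\wedge\nabla_\delta^{R-1}v$ defines a nonzero map
\[
\Wr:\lambda^R\to\det\cV_1\otimes\Omega^{R(R-1)/2},
\]
whose divisor has degree $O(s)$. We have $\delta^j\langle v,w\rangle=\langle\nabla_\delta^jv,w\rangle$ and $w(x)\ne0$. Cramer's rule then gives
\begin{equation}\label{E:mult}
\ord_x\Ha\le R-1+\ord_x\Wr .
\end{equation}
It is therefore enough to show that there are $o(ph)$ distinct multiple zeros.

Fix a large $m$. Let $\cI$ be the saturated image of the multiplication map $\lambda^+\otimes\cV_{m-1}\to\cV_m$, where $\lambda^+$ has rank two. The homogeneous coordinate ring of the Lagrangian Grassmannian is factorial, so two independent linear forms are coprime. Hence $\cI$ has corank
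\[
\dim V_m-2\dim V_{m-1}+\dim V_{m-2}\le c\,m^{-2}\dim V_m ,
\]
with $c>0$ depending only on $g$. Put $N=\lfloor m^2/2c\rfloor$. Let $\cJ$ consist of the sections of $\cI$ whose first $N-1$ derivatives lie in $\cI$. Its corank is at most $N$ times that of $\cI$, so $\cJ\ne0$. It is $G_1$-stable, and it is bounded because it arises from $\cI$ by iterating $\cU\mapsto\cU^-$. By Lemma \ref{L:eval}, the map $\cJ\to\nu^{-m}$ is nonzero. Its image is a quotient of $\cJ$, so its divisor of zeros has degree at most $mph+O_m(s)$.

Let $x$ be a multiple zero of $\Ha$. Discarding $O_m(s)$ points, we may assume that $f(x)\notin\partial$, that $\Wr(x)\ne0$, and that $\lambda^+\otimes\cV_{m-1}\to\cI$ is surjective at $x$. Both $v$ and $\nabla_\delta v$ pair to zero with $w$ at $x$. Hence every element of the fiber $\cI_x$ vanishes on $w(x)$. For a local section $u$ of $\cJ$, the function $u(w)$ and its first $N-1$ derivatives therefore vanish at $x$. Since $p>N$, it vanishes there to order at least $N$.

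So there are at most $mph/N+O_m(s)$ multiple zeros. Let $i\to\infty$ and then $m\to\infty$.
\end{proof}

\subsection{Logarithmic differentials}

Let $g\ge2$. Since the generic fiber $A$ is ordinary, over a separable closure of $k(C)$ the space $E$ is spanned by the $\F_p$-space $\Lambda$ of logarithmic invariant forms. This space has dimension $g$, and the polarization identifies it with $A[p](\bar{k(C)})$. Verschiebung $E\to E^{(p)}$ sends $\omega\in\Lambda$ to $\omega^{(p)}$.

Fix an irreducible polynomial representation $S$ of $\GL_g$ over $\Q$. Call a subbundle of $S(E)$ \emph{constant} if it is generically spanned by a subspace of $S(\Lambda)\otimes\bar\F_p$.

\begin{proposition}\label{P:constant}
The only $G_1$-stable constant subbundles of $S(E)$ are $0$ and $S(E)$.
\end{proposition}

\begin{proof}
Let $\cU$ be such a subbundle. Verschiebung embeds $\cU$ in $\cU'^{(p)}$, where $\cU'$ is the constant subbundle obtained by taking $p$th roots of the coefficients in $\bar\F_p$. After some number $r\ge1$ of such steps we return to $\cU$. Thus $\deg\cU\le p^r\deg\cU$, and $\deg\cU\ge0$. In particular, constant subbundles are bounded.

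A Lagrangian complement $z$ to $E$ in the generic fiber of $H$ gives a projection $\mathrm{pr}_z:H\to E$, and a connection $\nabla^z=\mathrm{pr}_z\circ\nabla$ on $E$. By (F3) we have $\nabla\Lambda\subset H^c\otimes\Omega$. So constant subbundles are stable under $\nabla^{H^c}$.

We show that $\cU$ is stable under every $\nabla^z$. Let $e_1,\dots,e_g$ be a local basis of $E$ with product $v$. For a local section $\zeta$ of $\cV_1$, define $\pi_\zeta:H\to E$ by
\[
\pi_\zeta(u)=\sum_j\langle e_1\wedge\dots\wedge e_{j-1}\wedge u\wedge e_{j+1}\wedge\dots\wedge e_g,\zeta\rangle\,e_j .
\]
On $E$ this is multiplication by $\langle v,\zeta\rangle$. If $\zeta$ spans $\det z$, it equals $\langle v,\zeta\rangle\mathrm{pr}_z$. Extend $\pi_\zeta\circ\nabla$ to $S(E)$ by the Leibniz rule, and take the second fundamental form of $\cU$. The result is linear in $\zeta$, so it defines an equivariant map of bounded bundles
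\[
\beta:\cV_1\to\lambda^{-1}\otimes\Hom(\cU,S(E)/\cU)\otimes\Omega .
\]
It vanishes on $\nu$. Lemma \ref{L:eval}, applied to the saturated image of the transpose, gives $\beta=0$, as required.

Fix a nonzero derivation of $k(C)$, and let $\theta:E\to E^\vee$ be the Kodaira--Spencer map, which is symmetric. The differences of the $\nabla^z$ are the maps $\sigma\theta$ with $\sigma:E^\vee\to E$ symmetric. These lie in the Lie algebra $\mathfrak s\subset\mathrm{End}(E)$ of the stabilizer of $\cU$. Over an algebraic closure write $\theta=\mathrm{diag}(1,\dots,1,0,\dots,0)$. Commutators of symmetric matrices span the skew-symmetric ones. It follows that $\mathfrak s$ contains every endomorphism that kills $\ker\theta$.

Let $Q\subset E$ be the annihilator of $\{\ell\in E^\vee:\ell\otimes E\subset\mathfrak s\}$. Then $Q\subset\ker\theta$. This construction commutes with field extension, so $Q$ defines a constant $G_1$-stable subbundle. On $\ker\theta$ the connections $\nabla$ and $\nabla^{H^c}$ agree. Hence $Q$ is a bounded horizontal subbundle of $H$, and $Q=0$ by Theorem \ref{T:irr}. Thus $\mathfrak s=\mathfrak{gl}_g$, which acts irreducibly on $S$ for large $p$.
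\end{proof}

\section{Families with ordinary generic fiber}\label{S:final}

\subsection{From an abelian variety to a marked curve}

Let $A/K$ have dense monodromy. Let $K_0\subset K$ be a function field over $k$ such that $K/K_0$ is separable of degree $n$, and assume $p>|\Gamma|$. Let $K'$ be the Galois closure of $K(A[4])$ over $K_0$. Let $G=\Gal(K'/K_0)$, and let $C$ be the curve with function field $K'$.

Choose level structures on the $n$ conjugates of $A$, the first being $A$ itself. They define a map $f:C\to X$, and an embedding $G\subset\Gamma$ for which $f$ is equivariant. This makes $C$ a marked curve, with
\[
G_1=\Gal(K'/K),\qquad f^*\cA_1=A_{K'},\qquad \deg f^*\lambda_1\le|\Gamma|\,h(A).
\]
Let $G_0=\{\tau\in G:\tau\circ f=f\}$. Then $C_0=C/G_0$ is also a marked curve for $G$. Its critical points are those that map to $\partial$ and those that ramify over $K_0$. Their preimages are the critical points of $C$.

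\begin{lemma}\label{L:line}
If $K_0=k(t)$, then the number $s$ of critical points of $C_0$ satisfies $s\ge1$ and $\genus(C_0)\le|\Gamma|s$.
\end{lemma}

\begin{proof}
The second statement follows from the tame Riemann--Hurwitz formula. If $s=0$, then $C_0=\mathbb P^1$ and $f^*\cA_1$ has good reduction everywhere. Its monodromy would be trivial.
\end{proof}

\begin{lemma}\label{L:twist}
In any characteristic other than $2$, some quadratic twist of $A$ has at most $s(A)+1$ places of bad reduction.
\end{lemma}

\begin{proof}
Take the places at which the image of inertia is exactly $\{\pm1\}$. Add one more place if their number is odd. Since $\mathrm{Pic}^0$ is $2$-divisible, there is a double cover branched at exactly these places. Twist by it, and apply the N\'eron--Ogg--Shafarevich criterion.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:ratio}]
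Suppose that there are counterexamples $A_i/K_i$ with $p_i\to\infty$. Quadratic twists change neither the hypotheses nor the conclusion. So we may assume that $A$ has at most $s(A)+1$ bad places. After passing to a subsequence there are two cases.

Suppose that $s(A)\ge1$ for all $i$. Take $K_0=K$. Let $x\in C$ lie above a place counted by $s(A)$. If the inertia group at $x$ contains some $\tau\ne\pm1$, then $\tau\circ f\ne f$, because dense monodromy forces the automorphism group of $A_{\bar K}$ to be $\{\pm1\}$. Otherwise a local quadratic twist of $A$ has unramified $4$-torsion, and hence semistable reduction. This reduction is not good, so $f(x)\in\partial$. In both situations $x$ is critical. Thus $C$ has at least $s(A)$ critical points. Its genus is $O(s(A))$ by Riemann--Hurwitz, and $\deg f^*\lambda_1=O(s(A))$. The sequence is balanced.

Suppose that $s(A)=0$ for all $i$. Then $h(A)$ and $\genus(K)$ are bounded. Take $K_0=k(t)$ with $n\le\genus(K)+1$. We may assume that $n$ is constant. The extension $K'/K_0$ is tame and has bounded degree and a bounded number of branch points. So $\genus(C)$ and $\deg f^*\lambda_1$ are bounded. By Lemma \ref{L:line}, $C$ has a critical point, and the sequence is again balanced.

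By Proposition \ref{P:ord}, $A$ is ordinary for large $i$. The character $\det\rho_A$ is the Kummer character of a $(p-1)$st root of the Hasse invariant. It is surjective by Proposition \ref{P:simple}. This settles $g=1$.

For $g\ge2$ let $\Delta$ be the image of $\rho_A$. A $\Delta$-stable subspace of $S(\Lambda)\otimes\bar\F_p$ gives a $G_1$-stable constant subbundle. By Proposition \ref{P:constant}, $\Delta$ is absolutely irreducible on $\mathfrak{sl}_g\otimes\det$ and on $\Sym^J$, where $J$ is Jordan's constant for $\GL_g$. If $|\Delta|$ were prime to $p$, then $\Delta$ would have an abelian subgroup of index at most $J$. Its irreducible representations would have dimension at most $J$, whereas $\dim\Sym^J>J$. So $\Delta$ has elements of order $p$. Their logarithms span a nonzero $\Delta$-stable subspace of $\mathfrak{sl}_g$, hence all of it. The one-parameter unipotent groups through these elements therefore generate $\SL_g$. By Nori's theorem \cite[Theorem B]{Nor}, for large $p$ the elements themselves generate $\SL_g(\F_p)$. So $\rho_A$ is surjective, a contradiction.
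\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $A_0$ and $A$ be the generic fibers of the family over $\C$ and of its reduction over $\bar\F_p$. By Abhyankar's lemma, the $2$-adic Tate module is tamely ramified along the \'etale boundary divisor. So $A_0$ and $A$ have the same monodromy group and the same inertia groups \cite[XIII]{SGA1}. In particular, $A$ has dense monodromy and $s(A)=s(A_0)$.

We also have $h(A)\le h(A_0)$. To see this, resolve the indeterminacy of the map from the smooth model of the base curve to the minimal compactification of the moduli space. The total degree of the ample class $\lambda$ is the same on the two fibers, and the exceptional components have nonnegative degree.

The Arakelov inequality \cite{Fal,DelF} says that a nonisotrivial semistable abelian scheme over a complex curve of genus $\gamma'$, with $s'$ bad fibers, has height at most $\frac g2(2\gamma'-2+s')$. Apply it to the level $4$ cover of the twist of $A_0$ given by Lemma \ref{L:twist}, and divide by the degree of the cover. We get
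\[
h(A)\le h(A_0)\le\tfrac g2\,(2\gamma-1+s(A)).
\]
Theorem \ref{T:ratio} now applies with $B=g(\gamma+1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:hyper}]
Assume $p>d$. Let $A$ be the Jacobian and let $e=\deg\disc_x\Phi$. The splitting field $K'$ of $\Phi$ is tame over $k(t)$. Its Galois group is transitive and is generated by the inertia groups at the roots of the discriminant. Each of these is generated by a transposition, so the group is $S_d$. Hence $A[2]$, and with it $V_2A$, is absolutely irreducible.

The representation $V_2A$ is also tame. At each root of the discriminant the fiber has one nonseparating node, and inertia acts by nontrivial transvections. So $s(A)\ge e$, and the Zariski closure of the monodromy group is connected and generated by transvections. An irreducible Lie subalgebra of $\mathfrak{sp}_{2g}$ generated by logarithms of transvections is all of $\mathfrak{sp}_{2g}$ \cite[Lemme 5.11]{DelW}. Thus $A$ has dense monodromy.

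Let $r_1,\dots,r_d$ be the roots of $\Phi$, and put $u_a=(r_a-r_1)/(r_2-r_1)$ for $a\ge3$. The function $u_a$ has a simple zero at a place with inertia $(1\,a)$, so it is separable. It takes the values $0,1,\infty$ only above the roots of the discriminant and above $t=\infty$. Riemann--Hurwitz gives $\deg u_a\le d!\,(e-1)$. Geometrically our curve is $y^2=x(x-1)\prod(x-u_a)$. Its moduli point is the image of $(u_3,\dots,u_d)$ under a morphism over $\Z[1/2]$ that depends only on $d$. Hence $h(A)\le B e\le Bs(A)$ with $B=B(d)$, and Theorem \ref{T:ratio} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gon}]
Take counterexamples with $p_i\to\infty$. Choose $K_0=k(t)$ with $n\le\gamma$. We may assume that $n$ is constant and that $K/K_0$ is separable. We work on the marked curves $C_0$. By Lemma \ref{L:line}, $s\ge1$ and $\genus(C_0)=O(s)$, so $\deg\Omega=O(s)$. By Proposition \ref{P:ord}, it suffices to prove that $h=\deg E$ is $O(s)$.

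(1) Put $E_0=E$ and $E_{j+1}=E_j^-$, formed inside $H$. These operations commute with separable extension of the function field, so the hypothesis gives $E_g=0$. The connection induces injections
\[
E_j/E_{j+1}\hookrightarrow(E_{j-1}/E_j)\otimes\Omega\hookrightarrow\dots\hookrightarrow E^\vee\otimes\Omega^{j+1}.
\]
Subsheaves of $H$ have degree at most $O(h)$, by \eqref{E:degree}. By (F3), subsheaves of $E^\vee$ then have degree at most $O(h/p)$. Summing over $j$ gives $h\le O(h/p)+O(s)$. Hence $h=O(s)$.

(2) If $df=0$, then $f$ factors through the relative Frobenius of $C_0$. The factor is again a marked curve, with the same genus and the same critical points, and it is not generically ordinary. So we may assume that $df\ne0$. Since $G$ is transitive on the factors, the Kodaira--Spencer form $\theta:\Sym^2E\to\Omega$ is nonzero. If it has rank two, its determinant gives $h\le\deg\Omega$.

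Suppose that $\theta$ has rank one, with kernel $W\subset E$. Then $2\deg(E/W)\le\deg\Omega$. The generic fiber is not supersingular, since its monodromy is infinite. So it has $p$-rank one, and $E\cap H^c$ is a line. This line is isotropic for $\theta$, because $H^c$ is horizontal and Lagrangian. It therefore equals $W$.

At the generic point, the Hasse--Witt map $H^c=(E^\vee)^{(p)}\to E^\vee$ has kernel $W$, and its image is the annihilator of $W$. As this map is not nilpotent, the composite
\[
W\subset(E^\vee)^{(p)}\longrightarrow(W^\vee)^{(p)}
\]
is nonzero. Thus $\deg W\le-p\deg W$, so $\deg W\le0$. We conclude that $h\le\frac12\deg\Omega=O(s)$.
\end{proof}

\end{document}
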